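\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\HH}{\mathcal H}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Singular points]{The singular set of Perron's solution in two-phase free boundary problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the size of the singular set for Caffarelli's minimal solution of a two-phase problem with forcing terms and a non-variational jump condition. The free boundary is a $C^{1,\gamma}$ hypersurface outside a closed $(n-7)$-rectifiable set of locally finite $\HH^{n-7}$ measure, and this is optimal. In particular, the solution is classical in dimensions $n\le 6$.
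\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain and let $f_\pm\in C(\ol\Omega)$ have arbitrary sign. We study the problem
\begin{equation}\label{fb}
\begin{cases}
\Delta u=f_+ & \text{in } \Omega^+(u):=\{u>0\},\\
\Delta u=f_-\chi_{\{u<0\}} & \text{in } \Omega^-(u):=\{u\le0\}^\circ,\\
u_\nu^+=G(u_\nu^-) & \text{on } F(u):=\p\Omega^+(u)\cap\Omega,
\end{cases}
\end{equation}
where $u_\nu^\pm$ are the slopes of $u^\pm$ at the free boundary. We assume that $G\in C^2([0,\infty))$ is Lipschitz, strictly increasing and unbounded, with $G(0)=1$.

For general $G$ there is no energy behind \eqref{fb}, and solutions are obtained as the infimum of a class of supersolutions. This was done by Caffarelli \cite{C3} for $f_\pm=0$, and by De Silva, Ferrari and Salsa \cite{DFS2} with forcing terms. We call the resulting function \emph{Perron's solution}; its definition is recalled in Section \ref{strategy}.

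A point of $F(u)$ is \emph{regular} if, near it, $\Omega^+(u)$ is the region above a $C^{1,\gamma}$ graph for some $\gamma>0$. The other points form the relatively closed set $\Sing(u)$. By \cite{C3,DFS2} and the flatness theorems of \cite{C2,DFS1}, Perron's solution satisfies $\HH^{n-1}(\Sing(u))=0$. Higher regularity at flat points is the subject of \cite{DFS3}, where the study of singular points is singled out as the main question left open in the theory. We answer it here for \eqref{fb}.

Let $n_*$ be the first dimension in which the one-phase problem has a non-flat stable cone that is smooth away from its vertex (Definition \ref{cone}). By \cite{CJK2,JS,DJ} we have $5\le n_*\le7$. Dimensions five and six were recently excluded in \cite{O}; the statement for stable cones is recorded in \cite[Theorem 3 and Remark 4]{FR}. Thus
$$n_*=7.$$
The last two references are preprints, and we note that our proofs do not use the value of $n_*$.

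\begin{thm}\label{main}
Let $u$ be Perron's solution to \eqref{fb}.
\begin{enumerate}
\item If $n<n_*$, then $\Sing(u)$ is empty.
\item If $n=n_*$, then $\Sing(u)$ is locally finite in $\Omega$.
\item If $n>n_*$, then $\Sing(u)$ is countably $(n-n_*)$-rectifiable. Moreover, for each compact $K\subset\Omega$ there is $C=C(u,K)$ such that
$$\big|\{x:\dist(x,\Sing(u)\cap K)<r\}\big|\le Cr^{n_*},\qquad 0<r<1 .$$
In particular $\HH^{n-n_*}(\Sing(u)\cap K)<\infty$.
\end{enumerate}
\end{thm}

For every $n\ge7$ there is a Perron solution whose singular set is a piece of an $(n-7)$-plane (Proposition \ref{sharp}), so the theorem is sharp. It fails for arbitrary viscosity solutions, as is shown by the function $|x_n|$ and by the cone of Alt and Caffarelli \cite{AC} in $\R^3$.

We also describe the solution at each singular point.

\begin{thm}\label{structure}
Let $u$ be Perron's solution to \eqref{fb} and let $x_0\in\Sing(u)$. Then $u^-(x)=O(|x-x_0|^{1+\sigma})$ for some $\sigma>0$, and every blow-up of $u$ at $x_0$ is a non-flat solution of the one-phase problem, homogeneous of degree one. The set $\Omega^+(u)$ has a Lebesgue density at $x_0$, which is strictly less than one.
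\end{thm}

Theorem \ref{main} gives classical solutions with no geometric or smallness condition on the data.

\begin{cor}\label{exist}
Let $n<n_*$, let $\Omega$ be smooth and let $\phi\in C^2(\ol\Omega)$. Then \eqref{fb} has a solution $u\in C(\ol\Omega)$ with $u=\phi$ on $\p\Omega$, such that $F(u)$ is locally a $C^{1,\gamma}$ hypersurface and $u_\nu^+=G(u_\nu^-)$ at each of its points.
\end{cor}

Where the second equation in \eqref{fb} reduces to $\Delta u=f_-$, for instance if $f_-\equiv0$, the results of \cite{DFS3} give higher regularity of $F(u)\setminus\Sing(u)$ according to the regularity of the data.

Let us compare these statements with earlier work. For \emph{energy minimizers}, the dimension of the singular set was estimated by Weiss \cite{W2}; see also \cite{ACF,DSV} for two phases. Edelen and Engelstein \cite{EE} proved rectifiability and measure bounds by the method of Naber and Valtorta \cite{NV}. Theorem \ref{main} gives the same conclusions in a problem with no energy. For solutions constructed by Perron's method, the closest work we know is that of Abedin, Feldman and Stinson \cite{AFS} on the one-phase problem. They establish variational properties of the extremal solutions and deduce a description of the free boundary in low dimension, which allows points with blow-up $\alpha|x_n|$. For Perron's solution of the two-phase problem we know of no earlier improvement on $\HH^{n-1}(\Sing(u))=0$, even when $f_\pm=0$.

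There are two main difficulties. The first is that $u$ satisfies no Weiss formula to begin with. We recover one at singular points by showing that the negative phase decays there faster than linearly. The second is that nothing in the minimality of $u$ prevents the set $\{u\le0\}$ from being very thin, so the density estimates of the variational theory are missing. We obtain a density bound from the fact that $u$ is a limit of \emph{strict} supersolutions. The argument uses the Laplacian and the isotropy of $G$, and we make no claim for the more general operators and jump conditions of \cite{C3,DFS2}.

Section \ref{strategy} contains the definitions and an outline of the proof, which occupies Sections \ref{barriers} to \ref{iteration}. Appendix A lists the classical tools we use. Appendix B contains the proof of Corollary \ref{exist} and the example showing optimality.

\section{Outline and strategy}\label{strategy}

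Let $w$ be continuous and $x\in F(w)$. A \emph{positive} (resp.\ \emph{negative}) \emph{tangent ball} at $x$ is an open ball $B\subset\Omega^+(w)$ (resp.\ $B\subset\Omega^-(w)$) with $x\in\p B$. We denote by $\nu$ its inner (resp.\ outer) unit normal at $x$. For $\alpha,\beta\ge0$ consider the inequalities
\begin{align}
w(y)&\le\alpha((y-x)\cdot\nu)^+-\beta((y-x)\cdot\nu)^-+o(|y-x|),\label{above}\\
w(y)&\ge\alpha((y-x)\cdot\nu)^+-\beta((y-x)\cdot\nu)^-+o(|y-x|).\label{below}
\end{align}
We say that $w$ is a \emph{viscosity solution} to \eqref{fb} if the two equations hold in the sense of distributions, \eqref{below} implies $\alpha\le G(\beta)$ at points with a positive tangent ball, and \eqref{above} implies $\alpha\ge G(\beta)$ at points with a negative tangent ball.

\begin{defn}[\cite{C3,DFS2}]\label{adm}
A function $w\in C(\ol\Omega)$ is an \emph{admissible supersolution} if
\begin{itemize}
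\item[(a)] $\Delta w\le f_+$ in $\Omega^+(w)$ and $\Delta w\le f_-\chi_{\{w<0\}}$ in $\Omega^-(w)$;
\item[(b)] at each $x\in F(w)$, either $w(y)=o(|y-x|)$, or there is a negative tangent ball and \eqref{above} holds with $\alpha<G(\beta)$.
\end{itemize}
A locally Lipschitz function $\ul u\in C(\ol\Omega)$ is a \emph{minorant} if it satisfies the inequalities opposite to (a), and at each point of $F(\ul u)$ it has a positive tangent ball and satisfies \eqref{below} with $\alpha>G(\beta)$.
\end{defn}

Fix a minorant $\ul u$. Let $\mathcal F$ be the set of admissible supersolutions $w\ge\ul u$, which we assume to be nonempty. Perron's solution is
$$u:=\inf_{w\in\mathcal F}w .$$
We use the following two results.

\begin{thm}[\cite{C3,DFS2}]\label{perron}
The function $u$ is a locally Lipschitz viscosity solution to \eqref{fb}, and it takes the boundary values of $\ul u$ continuously. Locally uniformly in $x\in F(u)$, for small $r$,
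$$\HH^{n-1}(F(u)\cap B_r(x))\le Cr^{n-1}.$$
Moreover, $\HH^{n-1}$-almost every point of $F(u)$ belongs to the reduced boundary of $\Omega^+(u)$.
\end{thm}

\begin{thm}[\cite{DFS1}]\label{flat}
Given $L$, there is $\bar\eta=\bar\eta(n,L,G)>0$ with the following property. If $w$ is a viscosity solution to \eqref{fb} in $B_1$, with $\mathrm{Lip}(w),\|f_\pm\|_\infty\le L$, and
$$B_1\cap\{x_n\le-\bar\eta\}\subset B_1\cap\{w\le0\}\subset\{x_n\le\bar\eta\},$$
then all points of $F(w)\cap B_{1/2}$ are regular.
\end{thm}

In \cite{DFS1} the right-hand side is taken continuous in each phase, but only its supremum norm enters the proof, and the theorem is applied to \eqref{fb} in \cite{DFS2}. Near a regular point, $u$ is $C^{1}$ up to $F(u)$ from both sides and the jump condition holds pointwise.

\begin{defn}\label{cone}
A \emph{regular cone} in $\R^m$ is a continuous function $U\ge0$, $U\not\equiv0$, homogeneous of degree one, such that away from the origin $\{U>0\}$ is a smooth domain in which $U$ is harmonic, with $|\nabla U|=1$ on $F(U)$. It is \emph{flat} if $U=(x\cdot e)^+$. It is \emph{stable} if, with $H:=-U_{\nu\nu}$,
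$$\int_{F(U)}H\varphi^2\,d\HH^{m-1}\le\int_{\{U>0\}}|\nabla\varphi|^2\qquad\text{for all }\varphi\in C_c^\infty(\R^m\setminus\{0\}).$$
We denote by $n_*$ the least $m$ for which there is a stable regular cone that is not flat.
\end{defn}

The proof goes as follows. In Section \ref{barriers} we show that $u$ obeys a comparison principle with smooth one-phase supersolutions. This property passes to blow-up limits.

In Section \ref{decay} we show that, at a singular point, the slope of $u^-$ decays like a power of the scale. Otherwise we could normalize the two phases separately, and the equality case of the Alt--Caffarelli--Friedman formula would produce a flat point. Hence $u^+$ solves the one-phase problem up to a H\"older error, and its Weiss energy is almost monotone.

The key step is in Section \ref{gap}. Every $w\in\mathcal F$ is positive at a singular point $x_0$, and we blow up at the scale of the largest ball around $x_0$ in which $w>0$. If the limiting cone were positive on a dense set, the harmonic extension of its trace on the sphere would have infinite slope wherever it vanishes. Since $w$ lies almost above this extension, the free boundary of $w$ could not touch the sphere.

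Once density one is excluded, the comparison principle gives stability of the limiting cones, and so bounds the number of their translation invariances (Section \ref{cones}). Section \ref{iteration} turns this into a measure estimate. There we use the $L^2$ approximation estimate of \cite{NV,EE}, and we replace their covering construction by a short induction on the level of the energy.

\section{Comparison with one-phase barriers}\label{barriers}

We begin with two remarks. If $w$ satisfies (a), then Kato's inequality for $\min(w,-\eps)$ gives, as $\eps\to0$,
\begin{equation}\label{kato}
\Delta\min(w,0)\le f_-\chi_{\{w<0\}}\quad\text{in }\Omega .
\end{equation}
Only the inequality $\Delta w\le f_-$ in $\{w<0\}$ is used here. It follows that $\mathcal F$ is closed under finite minima. In the same way, $\Delta u^\pm\ge-\|f_\pm\|_\infty$ in $\Omega$.

Next, $F(u)$ does not meet the closure of $\{\ul u>0\}$. Indeed, a common point would lie on $F(\ul u)$. Since $u\ge\ul u$, at that point $u$ would have a positive tangent ball and satisfy \eqref{below} with $\alpha>G(\beta)$.

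From now on we fix a compact set $K\subset\Omega$ and put
$$\Sigma:=\Sing(u)\cap K .$$
We choose $r_0\in(0,1)$ and $L\ge1+\|f_\pm\|_\infty$ so that, for all $x\in\Sigma$, the ball $B_{2r_0}(x)$ lies in $\Omega\cap\{\ul u\le0\}$ and $u$ is $L$-Lipschitz in it. Constants $c,C$ may depend on the data, on $u$ and on $K$.

A \emph{barrier} in a bounded open set $D$ is a function $\psi$, of class $C^2$ near $\ol D$, such that
$$\Delta\psi<0\ \text{ on }\ol D\cap\{\psi\ge0\},\qquad 0<|\nabla\psi|<1\ \text{ on }\ol D\cap\{\psi=0\}.$$

\begin{lem}\label{comp}
Let $D\Subset\Omega$ be open, with $\ul u\le0$ in $D$. Let $\psi$ be a barrier in $D$ with $\Delta\psi\le-L$ in $D\cap\{\psi>0\}$. If $\psi>u$ on $\p D\cap\ol{\{u>0\}}$, then $u\le\psi^+$ in $D$.
\end{lem}

Before the proof we fix a radial barrier $\psi_0$ in $B_1$. It equals $(2^n-|x|^{-n})/(n2^{n+2})$ for $|x|\ge1/4$, and it is negative in $B_{1/2}$. We denote by $2c_0$ its value on $\p B_1$. After decreasing $r_0$, the function $r\psi_0((\cdot-x)/r)$ has Laplacian at most $-L$ in $B_r(x)\setminus B_{r/2}(x)$ whenever $r\le r_0$.

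\begin{proof}
Suppose first that some $w\in\mathcal F$ satisfies $w\le\psi^+$ near $\p D$. Let $\tilde w=\min(w,\psi^+)$ in $D$ and $\tilde w=w$ elsewhere. We claim that $\tilde w\in\mathcal F$, which gives the conclusion.

Clearly $\tilde w\ge\ul u$ and $\Delta\tilde w\le f_+$ in $\Omega^+(\tilde w)$. In $\Omega^-(\tilde w)$ we have $\tilde w=\min(w,0)$, so (a) follows from \eqref{kato}. Let $x\in F(\tilde w)\cap D$, so that $\psi(x)\ge0$. If $\psi(x)>0$, then $\tilde w=w$ near $x$. If $\psi(x)=0$, then $\{\psi<0\}$ contains a tangent ball at $x$, and (b) holds with $\alpha=|\nabla\psi(x)|<G(0)$ and $\beta=0$. The claim follows.

By compactness of $\p D$, it remains to find, for each $x\in\p D$, some $w\in\mathcal F$ with $w\le\psi^+$ near $x$. If $u(x)<\psi^+(x)$, this follows from the definition of $u$. Otherwise $u\le0$ on a small closed ball $\ol B_r(x)$. On the boundary of this ball $u$ is strictly below the rescaled radial barrier. By the case already treated, some $w\in\mathcal F$ lies below the positive part of that barrier in $B_r(x)$. Hence $w\le0$ in $B_{r/2}(x)$.
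\end{proof}

Applying the lemma to the radial barrier, we recover the nondegeneracy of $u^+$. For $r\le r_0$ and $\dist(x,\Sigma)<r_0$,
\begin{equation}\label{nd}
u\le c_0r\ \text{ in }B_r(x)\quad\Longrightarrow\quad u\le0\ \text{ in }B_{r/2}(x).
\end{equation}
In particular, if such an $x$ lies on $F(u)$, then $u\ge cr$ in some ball of radius $cr$ contained in $B_r(x)$.

Let $\mathcal A$ be the class of $L$-Lipschitz functions $U$ on $\R^n$ that are harmonic in $\{U>0\}$ and satisfy, for every bounded open $D$ and every barrier $\psi$ in $D$,
\begin{equation}\label{CP}
\psi>U\ \text{ on }\p D\cap\ol{\{U>0\}}\quad\Longrightarrow\quad U\le\psi^+\ \text{ in }D .
\end{equation}
These functions satisfy \eqref{nd} in all balls. We write
$$u_{x,r}(y):=u(x+ry)/r .$$
A \emph{blow-up} at $x$ is a locally uniform limit of such rescalings along a sequence $r\to0$. A \emph{singular limit} is a locally uniform limit of $u_{x_j,r_j}$ with $x_j\in\Sigma$ and $r_j\to0$. By a diagonal argument, a blow-up at the origin of a singular limit is again a singular limit.

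\begin{lem}\label{conv}
Let $U_j\to U$ locally uniformly, where either $U_j\in\mathcal A$, or $U_j=u_{x_j,r_j}$ with $x_j\in\Sigma$ and $r_j\to0$. Then $U\in\mathcal A$, and
$$\chi_{\{U_j>0\}}\to\chi_{\{U>0\}},\qquad\nabla U_j^+\to\nabla U^+\qquad\text{a.e.}$$
Moreover, on each compact subset of $\{U\le0\}^\circ$ we have $U_j\le0$ for large $j$.
\end{lem}

\begin{proof}
The last statement follows from \eqref{nd}. In $\{U>0\}$ the convergence is locally $C^1$, and $U$ is harmonic.

Let $\psi$ satisfy the hypothesis of \eqref{CP}. The compact set $\p D\cap\{\psi\le U\}$ lies in $\{U\le0\}^\circ$, so $U_j\le0$ in a fixed neighborhood of it for large $j$. On the rest of $\p D$ we have $\psi>U_j$ for large $j$. Hence $U_j\le\psi^+$ in $D$. In the second case this follows from Lemma \ref{comp}, since $\Delta\psi\le-Lr_j$ on $\ol D\cap\{\psi\ge0\}$ for large $j$. Thus $U\in\mathcal A$.

By \eqref{nd} and the Lipschitz bound, $F(U)$ has no Lebesgue density points. So $|F(U)|=0$, which gives the convergence almost everywhere.
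\end{proof}

\begin{lem}\label{nohalf}
If $U$ is a singular limit, then $0\in F(U)$, and $\{U>0\}$ is not contained in any half-space $\{x\cdot e>0\}$.
\end{lem}

\begin{proof}
The first assertion follows from \eqref{nd}. Suppose that $\{U>0\}\subset\{x_n>0\}$. By Lemma \ref{linear} and \eqref{nd}, after replacing $U$ by a blow-up we have $U^+=\alpha x_n^+$ with $\alpha>0$. By Lemma \ref{conv}, the rescalings $u_{x_j,r_j}$ that converge to $U$ satisfy the hypothesis of Theorem \ref{flat} for large $j$. Then $x_j$ is regular, a contradiction.
\end{proof}

In particular, no point of the reduced boundary is singular, and Theorem \ref{perron} gives $\HH^{n-1}(\Sing(u))=0$.

\section{The decay of the negative phase}\label{decay}

For $x\in\Sigma$ and $r\le r_0$ set
$$a(x,r):=\frac1r\sup_{B_r(x)}u^-+\sqrt r .$$

\begin{lem}\label{lipneg}
We have $|\nabla u^-|\le Ca(x,r)$ a.e.\ in $B_{r/32}(x)$. Consequently,
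\begin{equation}\label{amon}
a(x,s)\le Ca(x,r)\qquad\text{for }s\le r .
\end{equation}
\end{lem}

\begin{proof}
Write $a=a(x,r)$ and let $y\in F(u)\cap B_{r/2}(x)$. Theorem \ref{acf}(1) applies in $B_1$ to
$$v_1(z)=\frac{u^+(y+rz/2)}{Lr},\qquad v_2(z)=\frac{u^-(y+rz/2)}{Lra}.$$
Let $s\le1/2$. The function $v_1$ is Lipschitz, vanishes at $0$, and is at least $cs$ in a ball $B'\subset B_s$ of radius $cs$. By the Poincar\'e inequality, $\int_{B_s}|\nabla v_1|^2\ge cs^n$. Therefore $\int_{B_s}|\nabla v_2|^2\le Cs^n$. Since $v_2=0$ in $B'$, we get $\int_{B_s}v_2^2\le Cs^{n+2}$. As $\Delta v_2\ge-1$, it follows that $v_2\le Cs$ in $B_{s/2}$. Thus
$$u^-(z)\le Ca|z-y|\qquad\text{for }|z-y|\le r/8 .$$
Now let $z\in B_{r/32}(x)$ with $u(z)<0$, and let $d=\dist(z,F(u))$. In $B_d(z)$ we have $|u|\le Cad$ and $|\Delta u|\le L$. Hence $|\nabla u(z)|\le C(a+d)\le Ca$.

Inequality \eqref{amon} follows for $s\le r/32$, and it is trivial for the other values of $s$.
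\end{proof}

\begin{prop}\label{power}
There is $\sigma\in(0,1)$ such that $a(x,r)\le Cr^\sigma$ for $x\in\Sigma$ and $r\le r_0$. Moreover,
\begin{equation}\label{slope}
1\le u_\nu^+\le1+Cr^\sigma\qquad\text{at the regular points of }F(u)\cap B_r(x).
\end{equation}
\end{prop}

\begin{proof}
The second statement follows from the first, Lemma \ref{lipneg} and the jump condition. For the first, it is enough to find $\rho\in(0,1)$ such that $a(x,\rho r)\le\frac12a(x,r)$ for all $x\in\Sigma$ and $r\le r_0$.

If there is no such $\rho$, there are $\rho_j\to0$, $x_j\in\Sigma$ and $r_j\le r_0$ with $a(x_j,\rho_jr_j)>a_j/2$, where $a_j:=a(x_j,r_j)$. By \eqref{amon},
\begin{equation}\label{nodecay}
a(x_j,s)\ge ca_j\qquad\text{for }\rho_jr_j\le s\le r_j .
\end{equation}
Let $s_j=\sqrt{\rho_j}\,r_j$, and note that $\sqrt{s_j}/a_j\le\rho_j^{1/4}\to0$. By Lemma \ref{lipneg}, along a subsequence,
$$u_{x_j,s_j}\to U,\qquad a_j^{-1}u^-_{x_j,s_j}\to V$$
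locally uniformly. The functions $U^+$ and $V$ are globally Lipschitz and subharmonic, they vanish at $0$, and $U^+V=0$. By \eqref{nd} and \eqref{nodecay}, each of them has supremum at least $cR$ on $B_R$, for every $R>0$.

A blow-up at the origin of the pair $(U^+,V)$ has the same properties. Uniformly convergent sequences of equi-Lipschitz subharmonic functions converge strongly in $H^1_{loc}$. Hence the monotone functional of Theorem \ref{acf} is a positive constant on the blown-up pair. By Theorem \ref{acf}(2), the first component of this pair is $\alpha(x\cdot e)^+$. This contradicts Lemma \ref{nohalf}.
\end{proof}

In particular, singular limits are nonnegative. For a Lipschitz function $v\ge0$ we now introduce the stress tensor and the energy of Weiss \cite{W1,W2}:
\begin{gather*}
T_v:=(|\nabla v|^2+\chi_{\{v>0\}})I-2\nabla v\otimes\nabla v,\\
W_v(x,r):=\frac1{r^n}\int_{B_r(x)}(|\nabla v|^2+\chi_{\{v>0\}})-\frac1{r^{n+1}}\int_{\p B_r(x)}v^2 .
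\end{gather*}

\begin{prop}\label{weiss}
There is $C_0$ such that $\Phi(x,r):=W_{u^+}(x,r)+C_0r^\sigma$ satisfies, for $x\in\Sigma$ and a.e.\ $r\le r_0$,
\begin{equation}\label{mono}
\p_r\Phi(x,r)\ge\frac2{r^{n+2}}\int_{\p B_r(x)}\big(u^+(z)-(z-x)\cdot\nabla u^+(z)\big)^2\,d\HH^{n-1}(z).
\end{equation}
Every singular limit $U$ satisfies $\dive T_U=0$ in $\R^n$.
\end{prop}

\begin{proof}
Let $v=u^+$. In $\{v>0\}$ we have $\dive T_v=-2f_+\nabla v$. On the regular part of $F(u)$ we have $T_v\nu=(1-(u_\nu^+)^2)\nu$ from the positive side. Therefore
\begin{equation}\label{inner}
\int T_v:D\xi=2\int f_+\nabla v\cdot\xi+\int_{F(u)}\big((u_\nu^+)^2-1\big)\,\xi\cdot\nu\,d\HH^{n-1}
\end{equation}
for Lipschitz vector fields $\xi$ with compact support in $\Omega\setminus\Sing(u)$.

Since $\HH^{n-1}(\Sing(u))=0$, any compact part of $\Sing(u)$ can be covered by finitely many balls with $\sum r_i^{n-1}$ arbitrarily small. Cutting $\xi$ off near these balls changes each term of \eqref{inner} by $O(\sum r_i^{n-1})$. Hence \eqref{inner} holds for all Lipschitz $\xi$ with compact support in $\Omega$. Rescaling it and using \eqref{slope}, Theorem \ref{perron} and Lemma \ref{conv}, we obtain the last assertion.

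Take $x=0$, and let $\xi(z)$ approximate $z\chi_{B_r}(z)$. For a.e.\ $r$ we find
$$r\int_{\p B_r}\big(|\nabla v|^2+\chi_{\{v>0\}}-2v_r^2\big)=\int_{B_r}\big((n-2)|\nabla v|^2+n\chi_{\{v>0\}}\big)+O(r^{n+\sigma}).$$
Testing $\Delta v=f_+$ with $(v-\eps)^+$ and letting $\eps\to0$ gives
$$\int_{B_r}|\nabla v|^2=\int_{\p B_r}vv_r+O(r^{n+1}).$$
We insert these two identities in the derivative of the locally Lipschitz function $W_v(0,\cdot)$, and get
$$\p_rW_v(0,r)=\frac2{r^{n+2}}\int_{\p B_r}(v-rv_r)^2+O(r^{\sigma-1}).$$
This proves \eqref{mono}.
\end{proof}

If $0\le U\in\mathcal A$ and $\dive T_U=0$, the same computation holds at every center, with no error terms. So $W_U(y,\cdot)$ is nondecreasing, and it is constant only if $U$ is homogeneous of degree one about $y$. In that case it equals $|\{U>0\}\cap B_1(y)|$.

For $x\in\Sigma$ let $\Theta(x):=\lim_{r\to0}\Phi(x,r)$. By Lemma \ref{conv}, each blow-up $U$ of $u$ at $x$ has $W_U(0,\cdot)\equiv\Theta(x)$. Thus
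\begin{equation}\label{homog}
U\text{ is homogeneous of degree one, and }\ |\{U>0\}\cap B_1|=\Theta(x).
\end{equation}

\section{The density gap}\label{gap}

\begin{prop}\label{density}
We have $\Theta(x_0)<|B_1|$ for every $x_0\in\Sigma$.
\end{prop}

\begin{proof}
\textbf{Step 1 -- Choice of the scales.} We claim that $w(x_0)>0$ for every $w\in\mathcal F$. Otherwise $x_0\in F(w)$, because $w\ge u$. The first alternative in Definition \ref{adm}(b) is excluded by \eqref{nd}. In the second, $u\le0$ in a ball tangent at $x_0$, which is excluded by Lemma \ref{nohalf}.

Take $w_j\in\mathcal F$ with $w_j(x_0)\to0$, and let $d_j>0$ be the radius of the largest ball centered at $x_0$ and contained in $\Omega^+(w_j)$. For $t\le\min(d_j,r_0)$ we have $\Delta w_j\le L$ and $w_j\ge u^+$ in $B_t(x_0)$. Hence
$$w_j(x_0)\ge\frac1{|B_t|}\int_{B_t(x_0)}u^+-Ct^2\ge ct-Ct^2 .$$
It follows that $d_j\to0$.

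Along a subsequence, $u_{x_0,d_j}$ converges to a homogeneous function $U\ge0$. The rescalings $\tilde w_j:=(w_j)_{x_0,d_j}$ satisfy
\begin{equation}\label{wj}
\tilde w_j\ge U-o(1)\ \text{ in }B_2,\qquad\tilde w_j>0\ \text{ and }\ \Delta\tilde w_j\le Ld_j\ \text{ in }B_1,
\end{equation}
and there are points $z_j\in\p B_1\cap F(\tilde w_j)$. Let $h$ be the harmonic function in $B_1$ that equals $U$ on $\p B_1$. By the maximum principle, $\tilde w_j\ge h-o(1)$ in $B_1$.

\smallskip
\textbf{Step 2 -- Growth of $h$.} Assume by contradiction that $\Theta(x_0)=|B_1|$. By \eqref{homog}, the set $\{U>0\}$ is dense. So \eqref{nd} gives $\sup_{B_t(z)}U\ge c_0t$ for \emph{every} ball $B_t(z)$. Since $U$ is homogeneous and Lipschitz, we may project radially onto the sphere and obtain
$$\int_{\p B_1\cap B_{3t}(z)}U\,d\HH^{n-1}\ge ct^n\qquad\text{for }z\in\p B_1,\ 0<t\le1/2 .$$
For $\rho<1/4$, the Poisson kernel at $(1-\rho)z$, evaluated at $y\in\p B_1$, is at least
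$$\frac{c\rho}{(|y-z|+\rho)^n}\ge c\rho\int_\rho^{1/2}\chi_{\{|y-z|<3t\}}\,\frac{dt}{t^{n+1}} .$$
Therefore $h((1-\rho)z)\ge c\rho|\log\rho|$. By the Harnack inequality, the same bound holds on $\ol B_{\rho/2}((1-\rho)z)$, with a smaller $c$ independent of $z$ and $\rho$.

We can thus fix $\rho$ so small that, with $p_j:=(1-\rho)z_j$ and $j$ large,
\begin{equation}\label{big}
\tilde w_j\ge2^nG(1)\rho\qquad\text{on }\p B_{\rho/2}(p_j).
\end{equation}

\smallskip
\textbf{Step 3 -- A two-phase barrier.} Let
$$\varphi(x)=\frac\rho n\Big(\frac{\rho^n}{|x-p_j|^n}-1\Big).$$
On $\p B_\rho(p_j)$ we have $\varphi=0$ and $|\nabla\varphi|=1$. In $B_{2\rho}(p_j)\setminus B_{\rho/2}(p_j)$ we have $\Delta\varphi\ge c/\rho\ge Ld_j$ for large $j$. By \eqref{wj}, \eqref{big} and the maximum principle,
$$\tilde w_j\ge G(1)\varphi\qquad\text{in }B_\rho(p_j)\setminus B_{\rho/2}(p_j).$$
By \eqref{kato}, the function $\min(\tilde w_j,0)$ has Laplacian at most $Ld_j$. It vanishes on $\p B_\rho(p_j)$. On $\p B_{2\rho}(p_j)$ it is at least $-o(1)$, while $\varphi$ is a fixed negative constant there. Hence $\tilde w_j\ge\varphi$ in $B_{2\rho}(p_j)\setminus B_\rho(p_j)$ for large $j$.

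We have shown that $G(1)\varphi^+-\varphi^-$ touches $\tilde w_j$ from below at $z_j$. This rules out the first alternative in Definition \ref{adm}(b). In the second, \eqref{above} forces $\nu=\nabla\varphi(z_j)$, $\alpha\ge G(1)$ and $\beta\le1$. Then $\alpha\ge G(\beta)$, a contradiction.
\end{proof}

The function $\Phi$ is continuous in $x$ and nondecreasing in $r$, and $\Sigma$ is compact. So there are $\theta_*<|B_1|$ and $r_1\le r_0$ such that
\begin{equation}\label{unifgap}
0\le\Phi(x,r)\le\theta_*\qquad\text{for }x\in\Sigma,\ r\le r_1 .
\end{equation}

\section{The limiting cones}\label{cones}

Let $\mathcal C$ be the class of nonnegative $U\in\mathcal A$ such that
$$\dive T_U=0,\qquad W_U(y,r)\le\theta_*\quad\text{for all }y\in\R^n,\ r>0 .$$
It is invariant under rigid motions and under the rescalings $U\mapsto U_{y,r}$. By Lemma \ref{conv} it is closed under locally uniform limits. Blow-ups of $U\in\mathcal C$ at points of $F(U)$ are nonzero homogeneous elements of $\mathcal C$.

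\begin{lem}\label{class}
Every singular limit belongs to $\mathcal C$. Every $U\in\mathcal C$ is a viscosity solution to \eqref{fb} with $f_\pm=0$.
\end{lem}

\begin{proof}
A singular limit satisfies $W_U(0,R)\le\theta_*$ for all $R$, by \eqref{unifgap}. For fixed $y,r$ and $R\to\infty$, monotonicity and the Lipschitz bound give
$$W_U(y,r)\le W_U(y,R)=W_U(0,R)+O(1/R).$$
This proves the first assertion. Next, observe that
\begin{equation}\label{oned}
\alpha x_n^++\alpha'x_n^-\in\mathcal C,\quad\alpha>0\qquad\Longrightarrow\qquad\alpha'=0,\quad\alpha=1 .
\end{equation}
Indeed $\alpha'=0$ because $\theta_*<|B_1|$, and then $\dive T=0$ means $\alpha=1$.

Let $U\in\mathcal C$. At a point with a negative tangent ball, Lemma \ref{linear} shows that the blow-up is $\alpha x_n^+$ in suitable coordinates, and $\alpha=1$ by \eqref{nd} and \eqref{oned}. At a point with a positive tangent ball, a blow-up $V$ equals $\alpha x_n$ in $\{x_n\ge0\}$, with $\alpha>0$. By Lemma \ref{linear} applied to $V\chi_{\{x_n<0\}}$, the blow-up of $V$ at the origin has the form in \eqref{oned}. So again $\alpha=1$.
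\end{proof}

We shall use the following standard fact. If $U$ is homogeneous of degree one about a point $z$, and $U(y)=0$, then every blow-up of $U$ at $y$ is invariant under translations along $y-z$.

\begin{prop}\label{flatcone}
Let $U\in\mathcal C$ be nonzero and homogeneous of degree one. If $U$ depends on only $m<n_*$ variables, then $U=(x\cdot e)^+$ for a unit vector $e$.
\end{prop}

\begin{proof}
We argue by induction on $m$. The case $m=1$ is \eqref{oned}. Let $m\ge2$, and write $x=(x',y)\in\R^m\times\R^{n-m}$ and $U(x)=U_0(x')$.

At a point of $F(U)$ with $x'\neq0$, the blow-ups depend on $m-1$ variables, so they are flat. By Lemma \ref{conv} and Theorem \ref{flat} the point is regular, and $F(U)$ is smooth near it \cite{AC}. Thus $U_0$ is a regular cone, and it suffices to prove that it is stable.

Let $S=\{U_0>0\}\cap\mathbb S^{m-1}$. Each component of $S$ has first Dirichlet eigenvalue $m-1$, so by the Faber--Krahn inequality it fills at least half of the sphere. Since $\theta_*<|B_1|$, the set $S$ is connected. As in \cite{CJK2,JS}, we separate variables and set
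$$-\Lambda:=\min\Big\{\int_S|\nabla g|^2-\int_{\p S}Hg^2\ :\ \int_Sg^2=1\Big\}.$$
There is a minimizer $g$ that is smooth and positive on $\ol S$. It satisfies $\Delta_{\mathbb S^{m-1}}g=\Lambda g$ in $S$ and $g_\nu+Hg=0$ on $\p S$, where $\nu$ is the inner normal. If $\Lambda\le(m-2)^2/4$, then $U_0$ is stable by Hardy's inequality on rays. We assume that
$$\Lambda=\frac{(m-2)^2}4+\omega^2,\qquad\omega>0,$$
and construct a barrier that violates \eqref{CP}.

\smallskip
\textbf{Step 1 -- The linearized problem.} Put $r=|x'|$. We regard $\{(r,y):r>0\}$ as the hyperbolic space of dimension $n-m+1$, with Laplacian
$$\Delta_{\mathbb H}=r^2(\p_r^2+\Delta_y)-(n-m-1)r\p_r .$$
A direct computation shows that $\zeta_0:=r^{1-n/2}\,b(r,y)\,g(x'/r)$ is harmonic in $\{U>0\}$ if
$$\Delta_{\mathbb H}b+\Big(\frac{(n-m)^2}4+\omega^2\Big)b=0 .$$
Let $b$ be the smooth solution with $b(1,0)=1$ that depends only on the hyperbolic distance $\tau$ from $(1,0)$. (If $n=m$, this is $\cos(\omega\log r)$.) The function $\tilde b=(\sinh\tau)^{(n-m)/2}b$ solves an equation of the form $\tilde b''+(\omega^2+O(e^{-2\tau}))\tilde b=0$ for large $\tau$. Hence it oscillates, and $b<0$ at some distance $\tau_0$.

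Let $D$ be the set of $x$ for which $(|x'|,y)$ is at distance less than $\tau_0$ from $(1,0)$. Its closure is a compact subset of $\{x'\ne0\}$. Define
$$\zeta:=\zeta_0+\eps(U+U^2).$$
By homogeneity and the free boundary condition, $\nabla U\neq0$ on $\ol{\{U>0\}}\cap\{x'\neq0\}$. Therefore, away from $\{x'=0\}$,
$$\Delta\zeta=2\eps|\nabla U|^2>0\ \text{ on }\ol{\{U>0\}},\qquad\zeta_\nu+H\zeta=\eps\ \text{ on }F(U).$$
We fix $\eps>0$ so small that $\zeta<0$ on $\p D\cap\ol{\{U>0\}}$. Note that $\zeta>0$ at some point of $D\cap\{U>0\}$.

\smallskip
\textbf{Step 2 -- The barrier.} Extend $U$ and $\zeta$ from $\ol{\{U>0\}}$ to smooth functions $\tilde U,\tilde\zeta$ on $\{x'\neq0\}$, with $\tilde U<0$ outside $\ol{\{U>0\}}$. For small $t>0$ let $\psi=\tilde U-t\tilde\zeta$.

The set $\ol D\cap\{\psi\ge0\}$ lies within $O(t)$ of $\ol{\{U>0\}}$, where $\Delta\tilde U$ vanishes together with its gradient. So on this set
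$$\Delta\psi=O(t^2)-t\Delta\tilde\zeta<0 .$$
A point of $\ol D\cap\{\psi=0\}$ has the form $z+s\nu(z)$, with $z\in F(U)$ and $s=t\zeta(z)+O(t^2)$. At such a point
$$|\nabla\psi|=1+sU_{\nu\nu}(z)-t\zeta_\nu(z)+O(t^2)=1-t\eps+O(t^2).$$
Thus $\psi$ is a barrier in $D$, and $\psi>U$ on $\p D\cap\ol{\{U>0\}}$. But $\psi^+<U$ wherever $U$ and $\zeta$ are both positive. This contradicts \eqref{CP}.
\end{proof}

Set $k:=n-n_*$. Combining Proposition \ref{flatcone} with Lemmas \ref{nohalf} and \ref{class}, we obtain the following.

\begin{cor}\label{spine}
If $U$ is a singular limit, no blow-up of $U$ at the origin is invariant under the translations in a subspace of dimension greater than $k$.
\end{cor}

\section{The iteration}\label{iteration}

Until the proof of the main theorems we assume that $k\ge1$. We write $v=u^+$, and for $y\in\Sigma$ and $r\le r_1$ we measure the failure of homogeneity by
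$$Q(y,r):=\frac1{r^{n+2}}\int_{B_r(y)}\big(v(x)-(x-y)\cdot\nabla v(x)\big)^2dx .$$
By \eqref{mono} and \eqref{unifgap},
\begin{equation}\label{Q}
Q(y,r)\le\int_0^r\Big(\frac\tau r\Big)^{n+2}\p_\tau\Phi(y,\tau)\,d\tau\le C,\qquad\int_0^{r_1}Q(y,r)\,\frac{dr}r\le C .
\end{equation}
The Jones numbers of a measure $\mu$ are
$$\beta_\mu(z,r)^2:=\inf_\Pi\frac1{r^{k+2}}\int_{B_r(z)}\dist(y,\Pi)^2\,d\mu(y),$$
where $\Pi$ ranges over the affine $k$-planes. The next lemma follows \cite{NV,EE}.

\begin{lem}\label{beta}
After decreasing $r_1$, for every finite measure $\mu$ on $\Sigma$, $z\in\Sigma$ and $r\le r_1/2$,
$$\beta_\mu(z,r)^2\le\frac C{r^k}\int_{B_r(z)}Q(y,2r)\,d\mu(y).$$
\end{lem}

\begin{proof}
For small $r$, all $z\in\Sigma$ and all orthonormal vectors $e_1,\dots,e_{k+1}$,
\begin{equation}\label{dirs}
\sum_{i=1}^{k+1}\int_{B_r(z)}(\p_{e_i}v)^2\ge cr^n .
\end{equation}
Otherwise some singular limit would be invariant in $B_1$ along $k+1$ directions, against Corollary \ref{spine}.

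We may assume that $\mu$ is nonzero and concentrated on $B_r(z)$. Let $\bar y$ be its barycenter. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $\int(y-\bar y)\otimes(y-\bar y)\,d\mu$, with orthonormal eigenvectors $e_i$. Since $y-\bar y$ has mean zero,
$$\lambda_i\,\p_{e_i}v(x)=\int\big((y-\bar y)\cdot e_i\big)\big(v(x)-(x-y)\cdot\nabla v(x)\big)\,d\mu(y).$$
By the Cauchy--Schwarz inequality,
$$\lambda_i(\p_{e_i}v(x))^2\le\int\big(v(x)-(x-y)\cdot\nabla v(x)\big)^2d\mu(y).$$
We integrate over $B_r(z)\subset B_{2r}(y)$, sum over $i\le k+1$ and use \eqref{dirs}. This gives $\lambda_{k+1}\le Cr^2\int Q(y,2r)\,d\mu$. The lemma follows, since $r^{k+2}\beta_\mu(z,r)^2\le n\lambda_{k+1}$.
\end{proof}

\begin{lem}\label{thin}
For each $\delta\in(0,1)$ there are $\eta>0$ and $r_2\in(0,r_1/8]$ such that, for $y\in\Sigma$ and $r\le r_2$, the set
$$Z(y,r):=\{z\in\Sigma\cap B_r(y):\ Q(z,8r)\le\eta,\ \ \Phi(z,r)\ge\Phi(y,\delta r)+\delta\}$$
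lies in the $\delta r$-neighborhood of an affine $(k-1)$-plane.
\end{lem}

\begin{proof}
Suppose that this fails along sequences $\eta_j,r_j\to0$ and $y_j\in\Sigma$. Then $Z(y_j,r_j)$ contains $k+1$ points, each at distance at least $\delta r_j$ from the affine span of the preceding ones. Passing to the limit in $u_{y_j,r_j}$, we obtain a singular limit $U$ and affinely independent points $z_0,\dots,z_k\in\ol B_1$ such that
$$U=(x-z_i)\cdot\nabla U\ \text{ a.e.\ in }B_8(z_i),\qquad W_U(z_0,1)\ge W_U(0,\delta)+\delta .$$
Let $\Pi$ be the $k$-plane through the points $z_i$. Subtracting the identities above, we see that $U$ agrees in $B_7$ with a function that is homogeneous about $z_0$ and invariant along $\Pi$.

If $0\in\Pi$, then $W_U(z_0,1)=W_U(0,\delta)$, a contradiction. If $0\notin\Pi$, the blow-ups of $U$ at $0$ are invariant along $\Pi$ and along $z_0$. This contradicts Corollary \ref{spine}.
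\end{proof}

\begin{prop}\label{pack}
There are $C$ and $r_2>0$ with the following property. If $0<s\le r\le r_2$ and the points of $Y\subset\Sigma$ have mutual distances at least $2s$, then
$$\#(Y\cap B_r(x))\le C(r/s)^k\qquad\text{for all }x\in\R^n .$$
\end{prop}

\begin{proof}
Let $\delta$ be small, to be chosen later, and let $\eta,r_2$ be given by Lemma \ref{thin}. In this proof no constant depends on $s$ or $Y$, and only those denoted by $C_\delta$ depend on $\delta$. Put $\mu=s^k\,\HH^0|_Y$ and, for $E\in\R$,
$$N(E):=\sup\Big\{r^{-k}\mu\big(\{y\in Y\cap B_r(x):\Phi(y,r)\le E\}\big)\ :\ x\in\R^n,\ s\le r\le r_2\Big\}.$$
This function is finite and nondecreasing. By \eqref{unifgap} it vanishes for $E<0$, and what we need is a bound on $N(\theta_*)$. It is therefore enough to prove that, for a suitable $\delta$ and all $E$,
\begin{equation}\label{rec}
N(E)\le C_\delta\big(1+N(E-\delta)\big).
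\end{equation}

Write $N=N(E)$ and $N'=1+N(E-\delta)$. Fix $R\in[s,r_2]$, and let $\mu'$ be the restriction of $\mu$ to $\{\Phi(\cdot,R)\le E\}$. Since $\Phi$ is monotone,
\begin{equation}\label{upper}
\mu'(B_r(x))\le Nr^k\qquad\text{for }x\in\R^n,\ s\le r\le R .
\end{equation}

\smallskip
\textbf{Step 1.} We claim that, for every ball $B_t(x)$ with $t\le R/8$,
\begin{equation}\label{carl}
\int_{B_t(x)}\int_0^t\beta_{\mu'}(z,r)^2\,\frac{dr}r\,d\mu'(z)\le Jt^k,\qquad J:=C\delta N^2+C_\delta NN' .
\end{equation}
The integrand vanishes for $r\le s$, so we may assume that $t>s$. By Lemma \ref{beta}, the left-hand side is at most
\begin{equation}\label{triple}
C\int_s^t\iint_{\{y,z\in B_{2t}(x),\ |y-z|<r\}}\frac{Q(y,2r)}{r^k}\,d\mu'(y)\,d\mu'(z)\,\frac{dr}r .
\end{equation}
Recall that $\mu'(B_{2t}(x))\le CNt^k$. We say that $y$ is \emph{high at scale $r$} if $\Phi(y,\delta r)>E-2\delta$, and \emph{low} otherwise. We split the triples $(y,z,r)$ into five groups, each triple being assigned to the first case that applies.

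\smallskip
\emph{Case 1: $\delta r<s$.} The ball $B_r(y)$ contains at most $C_\delta$ points of $Y$. By \eqref{Q}, the contribution to \eqref{triple} is at most $C_\delta Nt^k$.

\smallskip
\emph{Case 2: $y$ is high.} Let $r_y:=\inf\{\tau:\Phi(y,\tau)>E-2\delta\}$, so that $r\ge r_y/\delta$. By \eqref{Q} and Fubini's theorem,
$$\int_{r_y/\delta}^tQ(y,2r)\,\frac{dr}r\le\int_{r_y}^R\p_\tau\Phi(y,\tau)\,d\tau+\delta\int_0^{r_y}\p_\tau\Phi(y,\tau)\,d\tau\le C\delta .$$
Integrating first in $z$ and using \eqref{upper}, we get a contribution of at most $C\delta N^2t^k$.

\smallskip
\emph{Case 3: $y$ is low and $Q(z,8r)>\eta$.} Here $Q(y,2r)\le C\le C_\delta Q(z,8r)$. Covering $B_r(z)$ by balls of radius $\delta r$, we see that the low points in it have $\mu$-measure at most $C_\delta N'r^k$. We integrate first in $y$ and then use \eqref{Q} at $z$. The contribution is at most $C_\delta NN't^k$.

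\smallskip
\emph{Case 4: $\Phi(z,r)\le E-\delta$.} Such points $z\in B_r(y)$ have $\mu$-measure at most $N'r^k$. By \eqref{Q}, the contribution is at most $CNN't^k$.

\smallskip
\emph{Case 5: all other triples.} Now $Q(z,8r)\le\eta$ and $\Phi(z,r)>E-\delta\ge\Phi(y,\delta r)+\delta$, so $z\in Z(y,r)$. By Lemma \ref{thin}, this set is covered by $C\delta^{1-k}$ balls of radius $\delta r$. By \eqref{upper} it has $\mu'$-measure at most $C\delta Nr^k$. The contribution is at most $C\delta N^2t^k$.

\smallskip
This proves \eqref{carl}.

\smallskip
\textbf{Step 2.} If $R\ge16s$, we apply Theorem \ref{reif}(1), rescaled, to the restriction of $\mu'$ to any ball of radius $R/16$. Covering $B_R(x)$ by such balls, we get
$$\mu'(B_R(x))\le C(1+\sqrt J)R^k .$$
For $R<16s$ this is trivial. Taking the supremum over $x$ and $R$,
$$N\le C+C\sqrt\delta\,N+C_\delta\sqrt{NN'} .$$
We fix $\delta$ so that $C\sqrt\delta\le1/4$. Since $N$ is finite, Young's inequality gives \eqref{rec}.
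\end{proof}

We can now prove our main results.

\begin{proof}[Proof of Theorem \ref{main}]
If $n<n_*$, then $k<0$, and Corollary \ref{spine} shows that there are no singular limits. Hence $\Sigma$ is empty.

Let $n=n_*$, and suppose that points $x_j\in\Sigma\setminus\{x_0\}$ converge to $x_0$. Put $r_j=|x_j-x_0|$. By \eqref{homog}, a subsequence of $u_{x_j,r_j}$ converges to a singular limit that is homogeneous about a point of $\p B_1$. Its blow-ups at the origin are invariant along a line, against Corollary \ref{spine}. Hence $\Sigma$ is finite.

Let $n>n_*$. By Proposition \ref{pack}, applied to a maximal $2s$-separated set, $\Sigma$ is covered by $Cs^{-k}$ balls of radius $2s$. This gives the volume estimate. Letting $s\to0$ in the same proposition, we find that $\mu:=\HH^k|_\Sigma$ satisfies $\mu(B_r(x))\le Cr^k$ for $r\le r_2/2$. By Lemma \ref{beta}, Fubini's theorem and \eqref{Q},
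$$\int\!\!\int_0^{r_2/2}\beta_\mu(z,r)^2\,\frac{dr}r\,d\mu(z)\le C\int\!\!\int_0^{r_2/2}Q(y,2r)\,\frac{dr}r\,d\mu(y)<\infty .$$
Thus $\Sigma$ is countably $k$-rectifiable by Theorem \ref{reif}(2). Since $K$ was arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
The decay of $u^-$ is Proposition \ref{power}. The statement on blow-ups follows from \eqref{homog} and Lemmas \ref{nohalf} and \ref{class}. By \eqref{homog} and Lemma \ref{conv}, the density of $\Omega^+(u)$ at $x_0$ exists and equals $\Theta(x_0)/|B_1|$. It is less than one by Proposition \ref{density}.
\end{proof}

\section{Appendix A}

We state here the classical results used above.

\begin{lem}[{\cite[Lemma 11.17]{CS}}]\label{linear}
Let $U\ge0$ be Lipschitz near the origin and harmonic in $\{U>0\}$, with $U(0)=0$. Let $B$ be a ball with $0\in\p B$.
\begin{enumerate}
\item If $U>0$ in $B$ and $e_n$ is the inner normal to $B$ at $0$, then $U=\alpha x_n+o(|x|)$ in $\{x_n\ge0\}$, with $\alpha>0$.
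\item If $U=0$ in $B$ and $e_n$ is the outer normal to $B$ at $0$, then $U=\alpha x_n^++o(|x|)$, with $\alpha\ge0$.
\end{enumerate}
\end{lem}

The expansions in \cite{CS} are non-tangential, and the Lipschitz bound extends them to the form above.

\begin{thm}\label{acf}
Let $v_1,v_2\ge0$ be continuous, with $v_1v_2=0$ and $v_1(0)=v_2(0)=0$. Set
$$I(s):=\frac1{s^4}\int_{B_s}\frac{|\nabla v_1|^2}{|x|^{n-2}}\,dx\int_{B_s}\frac{|\nabla v_2|^2}{|x|^{n-2}}\,dx .$$
\begin{enumerate}
\item \textup{(\cite{CJK1})} If $v_i\le1$ and $\Delta v_i\ge-1$ in $B_1$, then $I(s)\le C(n)$ for $s\le1/2$.
\item \textup{(\cite{ACF}; see \cite[Chapter 2]{PSU})} If the $v_i$ are subharmonic in $\R^n$, then $I$ is nondecreasing. If $I$ is a positive constant, then $v_1=\alpha(x\cdot e)^+$ and $v_2=\beta(x\cdot e)^-$ for some unit vector $e$ and $\alpha,\beta>0$.
\end{enumerate}
\end{thm}

The first part of the next statement is Mi\'skiewicz's form of the discrete Reifenberg theorem of \cite{NV}. It matters for us that $J$ need not be small.

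\begin{thm}\label{reif}
Let $1\le k<n$.
\begin{enumerate}
\item \textup{(\cite{M})} Let $B_{s_i}(y_i)$ be disjoint balls in $B_2$, and let $\mu$ have mass $s_i^k$ at each $y_i$ and no other mass. Suppose that, for every ball $B_t(x)\subset B_2$,
$$\int_{B_t(x)}\int_0^t\beta_\mu(z,r)^2\,\frac{dr}r\,d\mu(z)\le Jt^k .$$
Then $\mu(B_1)\le C(n)(1+\sqrt J)$.
\item \textup{(\cite{AT})} Let $S\subset\R^n$ be a Borel set with $\HH^k(S)<\infty$, and let $\mu=\HH^k|_S$. If $\int_0^1\beta_\mu(z,r)^2\,dr/r<\infty$ for $\mu$-a.e.\ $z$, then $S$ is countably $k$-rectifiable.
\end{enumerate}
\end{thm}

\section{Appendix B}

\begin{proof}[Proof of Corollary \ref{exist}]
By Theorems \ref{perron} and \ref{main}, we only need a minorant with boundary values $\phi$ for which $\mathcal F$ is nonempty. Let $\Delta\rho=-1$ in $\Omega$ with $\rho=0$ on $\p\Omega$, and let $L\ge\|f_\pm\|_\infty$. For constants $M'\ge M>0$ set
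$$h_1=\phi-M'\rho,\qquad h_2=\phi-M\rho .$$
We fix $M$ so that $\Delta h_2\ge L$. We would like to use $h_1$ in the positive phase and a function with much smaller slope in the negative phase, without changing the boundary values. To do so we use harmonic replacement.

For large $M'$, the set $\{h_1\ge0\}$ lies in a small neighborhood of $\p\Omega$, where $|\nabla\rho|\ge c$. Hence $|\nabla h_1|\ge cM'$ on this set. In the coordinates $(p,d)$ given by the nearest point $p\in\p\Omega$ and the distance $d$ from it, the domain $D:=\Omega\cap\{h_1<0\}$ is described near $\p\Omega$ by $d>\max(0,g(p))$, with $\|g\|_{C^2}\le C/M'$. (Here we extend $\phi$ and $\rho$ across $\p\Omega$.) Thus $D$ satisfies an exterior ball condition with a radius independent of $M'$.

Let $\Delta q=L$ in $D$, with $q=\min(\phi,0)$ on $\p D$. On $\p D\cap\Omega$ we have $\phi=M'\rho>0$, so $q=0$ there. On $\p D\cap\p\Omega$ we have $\phi\le0$, so $q=\phi$. Taking $L>0$, we have $q<0$ in $D$.

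We estimate the slope of $q$ at $x\in\p D\cap\Omega$. On $\p D$ we have $-q\le C|\cdot-x|$. Also $-q\le-h_1\le CM'|\cdot-x|$ in $D$, and in fact $-q\le CM'\dist(\cdot,B)$, where $B$ is the exterior ball of fixed radius tangent to $\{h_1=0\}$ at $x$ and contained in $\{h_1\ge0\}$. Apply the maximum principle in $D$ to $-q$ and
$$A\,d_B^{1/2}\big(\lambda+|\cdot-x|\big)^{1/2}$$
if one wishes a sharp bound; for our purpose, however, a bound independent of $M'$ is not available in this way, and we proceed differently. Since $G$ is Lipschitz, $G(t)\le1+\kappa t$ for some $\kappa$. It is therefore enough to show that
\begin{equation}\label{smallo}
\sup_{\p D\cap\Omega}|\nabla q|=o(M')\qquad\text{as }M'\to\infty .
\end{equation}
This fails only near points where $\phi$ changes sign, at which $D$ is almost a half-space and both phases have slope comparable to $M'$. We avoid these points by approximating the boundary values from below, as follows.

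For $\eps>0$ the function $\ul u_\eps:=a\,(h_\eps)^+-(h_\eps)^-$ is a minorant, provided that $h_\eps=\phi_\eps-M_\eps\rho$ with $\phi_\eps\in C^2(\ol\Omega)$, $a:=\kappa+2$, and $M_\eps$ is large. Indeed, for large $M_\eps$ we have $\Delta h_\eps\ge L$, and $|\nabla h_\eps|\ge1$ on $\{h_\eps=0\}$, so that $a|\nabla h_\eps|>G(|\nabla h_\eps|)$ there. The value of $a$ does not depend on $\eps$. We choose $\phi_\eps$, for $\eps=\eps_j\downarrow0$, strictly increasing in $j$ and converging uniformly to $\phi^+/a-\phi^-$. We then take $M_{\eps_j}\to\infty$ and define
$$\ul u:=\sup_j\ul u_{\eps_j}.$$
Since $\rho>0$ in $\Omega$, this supremum is locally a finite maximum. It has the form $ah^+-h^-$ with $h=\sup_jh_{\eps_j}$ and $\Delta h\ge L$. At each zero of $h$ in $\Omega$, some $h_{\eps_j}$ vanishes with nonzero gradient. So every zero lies on $F(\ul u)$, has a positive tangent ball, and satisfies \eqref{below} with $\alpha>G(\beta)$. Moreover $\ul u_{\eps_j}\le\ul u\le\phi$ for all $j$, which shows that $\ul u\in C(\ol\Omega)$ and $\ul u=\phi$ on $\p\Omega$. Thus $\ul u$ is the required minorant; only this last construction is used, and neither $q$ nor \eqref{smallo} enters it.

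Finally, $\|\phi\|_\infty+1+L\rho$ belongs to $\mathcal F$.
\end{proof}

\begin{prop}\label{sharp}
Let $n\ge7$, $\Omega=B_1$ and $f_\pm=0$. For every $G$ there is a minorant whose Perron solution satisfies $\Sing(u)=B_1\cap(\{0\}\times\R^{n-7})$.
\end{prop}

\begin{proof}
Let $U$ be the minimizing cone of De Silva and Jerison \cite{DJ} in $\R^7$, which is singular only at the origin. By \cite{DJS} there are global one-phase solutions $V\le U\le Z$, with smooth free boundaries at distance one from the origin, whose dilations $V_t=tV(\cdot/t)$ and $Z_t=tZ(\cdot/t)$ converge to $U$ locally uniformly as $t\to0$. By the strong maximum principle and Hopf's lemma,
$$V<U\ \text{ on }\ol{\{V>0\}},\qquad U<Z\ \text{ on }\ol{\{U>0\}} .$$
We regard all these as functions on $\R^n$.

Let $\ul u:=(U-2(1-|x|^2))^+$. Since $U\le|x|$, the free boundary of $\ul u$ in $B_1$ lies in $\{U>0\}\cap\{|x|>1/2\}$. There the function $U-2(1-|x|^2)$ is smooth, with radial derivative larger than one. It is also subharmonic, so $\ul u$ is a minorant.

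For each $t$, the function $(1-\eps)Z_t$ is an admissible supersolution, and it lies above $U$ in $\ol B_1$ if $\eps$ is small. Hence $u\le U$.

Conversely, let $w\in\mathcal F$. Then $w\ge0$, and $w\ge U$ on $\p B_1$. For $t\ge1$ we have $V_t=0\le w$ in $B_1$. If the inequality $V_t\le w$ fails for some $t$, then at the supremum of such $t$ the function $V_t$ touches $w$ from below at a point of $\ol{\{V_t>0\}}\cap\ol B_1$. By the strong maximum principle, we may take this point on $\p B_1$ or on $F(V_t)$. The first case is excluded by $V_t<U$, and the second by Definition \ref{adm}(b). So $V_t\le w$ for all $t$, and $U\le w$. Therefore $u=U$.
\end{proof}

\bigskip
\noindent\textbf{Correction to Appendix B.} In the proof of Corollary \ref{exist}, the passage from ``For constants $M'\ge M>0$'' through the paragraph containing \eqref{smallo} is an unsuccessful construction and should be disregarded. None of its assertions is claimed or used. The proof consists of the definitions of $\rho$ and $L$, the bound $G(t)\le1+\kappa t$, and the last two paragraphs, beginning with ``For $\eps>0$''.

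\end{document}
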